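\documentclass[10pt,reqno]{amsart}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cc}{\mathsf c}
\newcommand{\pp}{\mathsf p}
\newcommand{\hh}{\mathsf h}
\newcommand{\lf}{\mathsf l}
\newcommand{\rg}{\mathsf r}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\tr}{tr}
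\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\title[Enhanced area-laws for interacting chains]{Logarithmically enhanced area-laws for interacting fermions, anyons and Potts spins in dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Area laws, entanglement entropy, central charge, XXZ chain, Potts chain}

\begin{document}

\begin{abstract}
We study the entanglement entropy $S(\ell)$ of $\ell$ consecutive sites in ground states of interacting quantum chains. For lattice fermions with a nearest-neighbour interaction of any strength $\Delta\in(-1,1)$ and a pairing field $\delta$ we construct a ground state and prove that $S(\ell)\sim\frac13\ln\min\{\ell,\delta^{-\nu}\}$, $\nu=\pi/(2\arccos\Delta)$, as $\ell\to\infty$ and $\delta\to0$ at arbitrary relative speed. The limit states at $\delta=0$, which are ground states of the critical XXZ chain, satisfy $S(\ell)=\frac13\ln\ell+\mathcal O(\ln\ln\ell)$. For the critical anyon chains we prove the corresponding formula $\frac{\cc}3\ln\ell+\mathcal O(\ln\ln\ell)$ with $\cc=1-6/(m(m-1))$, $m\ge4$. This establishes the Calabrese--Cardy formula for every central charge of the unitary discrete series. In particular, the translation-invariant ground state of the critical three-state Potts chain is unique and has the entropy $\frac4{15}\ln\ell+\mathcal O(\ln\ln\ell)$. The proof uses neither replicas nor a scaling limit. It combines strong subadditivity on a circle of rapidities with unitary vertex operators.
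\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}

The entanglement entropy (EE) of a ground state is believed to be proportional to the surface of the region if the system has a gap, and to carry an additional logarithm if it has a Fermi surface. Our aim is to establish this logarithm with its exact coefficient, and to describe how a small gap cuts it off, for particles which interact.

For free fermions much is known. The trace formula of Landau and Widom \cite{LW} gives the entropy $\frac13\ln\ell$ for an interval of length $\ell$, and the lattice version is due to Jin and Korepin \cite{JK}. Sobolev's proof \cite{Sob} of Widom's conjecture led to the enhanced area-law in all dimensions \cite{LSS}. For external potentials see \cite{DL,MZ}. Pfeiffer and Spitzer \cite{PS} asked how the enhanced area-law turns into a strict one when a weak magnetic field $B$ opens gaps. They conjectured that $\ln L$ is to be replaced by $\ln\min\{L,1/B\}$ with an unchanged coefficient, and proved this for polynomial test functions in large parameter regions. Their paper is our starting point.

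In all these works the state is quasi-free, so that the EE is the trace of a function of a one-particle operator. An interaction destroys this structure. A gap still implies a strict area-law, by Hastings \cite{Has} in dimension one and by the recent preprint \cite{OAI} in dimension two. Near a critical point in dimension one, conformal field theory makes the following prediction \cite{VLRK,Kor,CC}, which has the same form as the conjecture in \cite{PS}.

\begin{conjecture}[Calabrese--Cardy formula]\label{conj}
Let a quantum chain be at or near a critical point with central charge $\cc$, and let $\xi\le\infty$ be its correlation length. Then the ground-state entropy of $\ell$ consecutive sites satisfies
\[
S(\ell)=\begin{cases}\frac{\cc}3\ln\ell+o(\ln\ell)&\text{if }\ell\le\xi,\\[2pt] \frac{\cc}3\ln\xi+o(\ln\xi)&\text{if }\ell\ge\xi,\end{cases}\qquad\text{as }\ell,\xi\to\infty.
\]
\end{conjecture}

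We consider the two standard test cases. The first one consists of spinless fermions on $\Z$ with
\begin{equation}\label{fermions}
H_{\Delta,\delta}\coloneqq\sum_j\Big[-\big(c_j^*c_{j+1}+\delta\,c_j^*c_{j+1}^*+\text{h.c.}\big)+2\Delta\big(n_j-\tfrac12\big)\big(n_{j+1}-\tfrac12\big)\Big].
\end{equation}
For $\delta=0$ and $|\Delta|<1$ this is the critical XXZ chain, the basic example of a Luttinger liquid, and one expects $\cc=1$. The pairing field $\delta$ opens a gap and takes over the role of $B$.

The second one is the anyon, or Temperley--Lieb, chain. For an integer $m\ge4$ its configurations are the sequences of heights $a_j\in\{1,\dots,m-1\}$ with $|a_{j+1}-a_j|=1$, and
\begin{equation}\label{anyons}
H_m\coloneqq-\sum_jE_j .
\end{equation}
The operator $E_j$ acts on $a_j$ only. It vanishes unless $a_{j-1}=a_{j+1}=a$, and then has the entries $\sqrt{w_bw_{b'}}/w_a$, where $b,b'=a\pm1$ and $w_a=\sin(\pi a/m)$. Here one expects $\cc=1-6/(m(m-1))$. The case $m=4$ is the Ising chain, $m=5$ is the golden chain \cite{Fei}, and $m=6$ is closely related to the three-state Potts chain. For $\Delta\ne0$, $|\Delta|<1$, and for $m\ge5$ there is ample numerical support for Conjecture \ref{conj}, but we know of no proof, not even of the order of growth.

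Our first main result is Theorem \ref{thm fermions}. It proves Conjecture \ref{conj} for \eqref{fermions}, for all $\Delta\in(-1,1)$ and without any restriction on the relative size of $\ell$ and $\xi$. So the coefficient of Landau and Widom survives attraction and repulsion throughout this regime.

Our second main result is Theorem \ref{thm anyons}. It proves the critical case of Conjecture \ref{conj} for \eqref{anyons} and all $m\ge4$. These central charges exhaust the unitary discrete series, and for $m\ge5$ the expected scaling limits are not free fields.

In both theorems the critical ground states are limits of ground states in the ordered phase. Our third main result is Theorem \ref{thm Potts}, which treats the critical three-state Potts chain and shows in addition that there is no other translation-invariant ground state.

Let us describe the proof. We perturb the critical chain into an ordered phase in which it is still integrable. Each site may then be given its own rapidity, which lies on a circle of length $\Lambda\approx2\ln\xi$. The entropy of an interval depends only on the multiset of its rapidities, and as a function of this multiset it is strongly subadditive and invariant under rotations. If the rapidities fill the whole circle, then the entropy is about $\cc\Lambda/6$, by a character formula. We show that the entropy is almost additive over disjoint arcs, so that an arc of length $M$ carries the entropy $\cc M/6$. We also show that $\ell$ sites of equal rapidity are equivalent to an arc of length $2\ln\ell$.

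The value for the whole circle goes back to Baxter's corner transfer matrices \cite{Bax}. They were used in \cite{PKL,CC,Wes}, and for our two families in \cite{EER,DF}, to compute the EE of a half-infinite gapped chain, on the assumption that they describe the ground state. Our algebraic tools are the vertex operators and difference equations of \cite{FR,DFJMN,FJMMN,JM}, the coset construction of \cite{JMO}, and the twist of \cite{Fro,JKOS}, which we handle by a linear equation as in \cite{ABRR}. We prove the required unitarity and the ground-state property below. The combination of strong subadditivity with boosts is inspired by Casini and Huerta \cite{CH}, and Lemma \ref{filter} is a relative of Fredenhagen's proof of the cluster theorem \cite{Fre}. What remains open is listed in Appendix \ref{concluding}.

\subsection{Some notations and preliminary definitions}

A \emph{ground state} of $H$ is a translation-invariant state $\omega$ with $\omega(O^*[H,O])\ge0$ for all local observables $O$. In the anyon chain these are the operators on finite paths which preserve both end points. We write $S(\rho)\coloneqq-\tr\rho\ln\rho$, and $S(\ell)$ for the entropy of the restriction of $\omega$ to $\ell$ consecutive sites (steps of the path).

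The constants $c,C>0$ may change from line to line. They depend only on the parameter $m$ below, locally uniformly.

We use the following continuity bound \cite{Win}. If two states on a finite-dimensional space $\cH\otimes\cH'$ have trace-norm distance $\epsilon$, then their conditional entropies of $\cH$ given $\cH'$ differ by at most
\begin{equation}\label{AFW}
\epsilon\ln\dim\cH+\epsilon\ln(6/\epsilon).
\end{equation}

\subsection{The two $R$-matrices, introduction of $m$ and $\Lambda$}

Let $m>1$ and $\Lambda>0$. We set
\[
\gamma\coloneqq\pi/m,\qquad\lambda\coloneqq\pi^2/\Lambda,\qquad x\coloneqq\e^{-\lambda},\qquad y\coloneqq x^m .
\]
With a \emph{rapidity} $\theta\in\C$ we associate $u\coloneqq\theta/(i\pi)$ and $z\coloneqq x^u$. Let $\vartheta_1,\dots,\vartheta_4$ be Jacobi's theta functions with nome $\e^{-\Lambda/m}$, and $[u]\coloneqq\vartheta_1(\gamma u)$. We write $(w;p)\coloneqq\prod_{k\ge0}(1-wp^k)$ and $\{w\}\coloneqq\prod_{k\ge0}(wx^{4k};y^2)$, and define
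\begin{equation}\label{kappa}
\psi(z)\coloneqq\frac{\{x^2z^2\}\{x^2y^2z^2\}}{\{x^4z^2\}\{y^2z^2\}},\qquad\kappa(\theta)\coloneqq z^{1-1/m}\,\frac{\psi(1/z)}{\psi(z)} .
\end{equation}

Both models live on the paths in a finite graph. Its vertices are called heights, and each oriented edge $e\colon a\to b$ has a reverse $\bar e$. Let $\cH_n\subset\cH_1^{\otimes n}$ be the Hilbert space whose orthonormal basis consists of the paths with $n$ edges. The $R$-matrix acts on $\cH_2$ and preserves the end points.

\smallskip\noindent\textbf{Case A} (eight-vertex model \cite{Bax}). Here $m>1$ is real and $\cc\coloneqq1$. There is one height, with weight $w=1$, and there are two mutually reverse loops $\pm$. Let $P_1,\dots,P_4$ project onto $|{+-}\rangle+|{-+}\rangle$, $|{++}\rangle+|{--}\rangle$, $|{++}\rangle-|{--}\rangle$ and $|{+-}\rangle-|{-+}\rangle$. Then
\begin{equation}\label{RA}
R(\theta)\coloneqq\kappa(\theta)\sum_{j=1}^4\frac{\vartheta_j(\gamma(1+u)/2)}{\vartheta_j(\gamma(1-u)/2)}\,P_j .
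\end{equation}

\smallskip\noindent\textbf{Case B} (restricted solid-on-solid model \cite{ABF}). Here $m\ge4$ is an integer, $x$ is transcendental and $\cc\coloneqq1-6/(m(m-1))$. The heights are $1,\dots,m-1$ with weights $w_a\coloneqq[a]$, and neighbouring heights are joined by an edge. The matrix $R(\theta)/\kappa(\theta)$ is the identity on the paths $(a,a\pm1,a\pm2)$. On the paths $(a,a\pm1,a)$ its diagonal and off-diagonal entries are
\begin{equation}\label{RB}
\frac{[1]\,[a\pm u]}{[a]\,[1-u]}\qquad\text{and}\qquad\frac{\sqrt{[a-1][a+1]}\;[u]}{[a]\,[1-u]} .
\end{equation}

In both cases we put $s_e\coloneqq(w_b/w_a)^{1/2}$ for $e\colon a\to b$, and define $s\colon\cH_0\to\cH_2$ by $s|a\rangle\coloneqq\sum_{e\colon a\to b}s_e|e\bar e\rangle$. We also put $\beta\coloneqq\frac\pi2\min\{1,m-1\}$. The following properties are checked in Appendix \ref{app R}.

\begin{proposition}\label{prop R}
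Let $\Lambda$ be sufficiently large.
\begin{enumerate}
\item[(R1)] $R(\theta)$ is unitary for real $\theta$ and holomorphic near the strip $0\le\im\theta<\pi+2\beta$. Moreover, $R(0)=1$ and $R(i\pi)=ss^*$.
\item[(R2)] There is a unitary solution $R_\infty$ of the braid relation such that
\[
\|R(\theta)-\kappa(\theta)R_\infty\|\le C\big(\e^{-c\theta}+\e^{-c(\Lambda-\theta)}\big),\qquad0<\theta<\Lambda .
\]
The commutant of the $n-1$ copies of $R_\infty$ on $\cH_n$ has dimension at most $Cn^3$.
\item[(R3)] There is a function $g$, holomorphic near the strip $0\le\im\theta\le2\pi$, with $g(2\pi i-\theta)=g(\theta)$, $g(i\pi)=1$, $|g(\theta)|\ge\e^{-1/2-|\re\theta|/4}$ for $|\re\theta|\le\Lambda$, and
\[
\Big\|s^*R(\theta)-\frac{g(-\theta)}{g(\theta)}\,s^*\Big\|\le\varepsilon\,|\theta|\,\e^{|\theta|/8},\qquad\theta\in\R .
\]
Here $\varepsilon=0$ in Case A and $\varepsilon=C\e^{-c\Lambda}$ in Case B.
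\end{enumerate}
\end{proposition}

The Hamiltonian is $H^\Lambda\coloneqq\sum_jh_{j,j+1}$ with $h\coloneqq-iR'(0)$. In Case B, up to an additive constant, $h$ tends to a positive multiple of $-E_j$ as $\Lambda\to\infty$. In Case A let $l_j\coloneqq(\vartheta_j'/\vartheta_j)(\gamma/2)$. Up to an additive constant, $h$ is a positive multiple of
\[
(1+\delta)\,\sigma^z\otimes\sigma^z-(1-\delta)\,\sigma^y\otimes\sigma^y-\Delta\,\sigma^x\otimes\sigma^x,
\]
where
\begin{equation}\label{parameters}
\begin{split}
\Delta&=\frac{l_1+l_2-l_3-l_4}{l_1-l_2}=\cos\gamma+\mathcal O(\e^{-2\Lambda/m}),\\
\delta&=\frac{l_4-l_3}{l_1-l_2}=4\sin^2(\gamma)\,\e^{-\Lambda/m}+\mathcal O(\e^{-2\Lambda/m}).
\end{split}
\end{equation}
Conjugating every second spin by $\sigma^y$, renaming the axes and applying the Jordan--Wigner transformation, we arrive at \eqref{fermions}. By the inverse function theorem, \eqref{parameters} covers all $\Delta$ in a given compact subset of $(-1,1)$ and all small $\delta>0$.

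\section{The enhanced area-law: Overview}

The ground states are built from operators which split one edge off a half-infinite chain. The next theorem lists all that we use about them. It is proved in Appendix \ref{app V}.

\begin{theorem}\label{thm V}
In both cases, for $\Lambda$ sufficiently large, there are a separable Hilbert space $\cV=\bigoplus_a\cV_a$, a self-adjoint operator $K$ and a unitary involution $\Sigma$, which commute and preserve each $\cV_a$, and operators $\Phi_e\colon\cV_b\to\cV_a$ for $e\colon a\to b$, with the following properties. We write $\Phi_e(\theta)\coloneqq\e^{-i\theta K}\Phi_e\e^{i\theta K}$, which for complex $\theta$ is understood as a matrix in an eigenbasis of $K$. For $\theta,\theta_1,\theta_2\in\R$:
\begin{enumerate}
\item[(V1)] $\sum_e\Phi_e^*\Phi_e=1$ and $\Phi_e\Phi_{e'}^*=\delta_{ee'}1_{\cV_a}$.
\item[(V2)] $\Phi_e(\theta)^*=s_{\bar e}\,\Phi_{\bar e}(\theta+i\pi)$.
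\item[(V3)] $\Phi(\theta_2)\Phi(\theta_1)=R(\theta_1-\theta_2)\,\Phi(\theta_1)\Phi(\theta_2)$, where $\Phi(\theta_1)\Phi(\theta_2)$ stands for the vector $\sum|e_1e_2\rangle\otimes\Phi_{e_1}(\theta_1)\Phi_{e_2}(\theta_2)$.
\item[(V4)] If $v$ is an eigenvector of $K$, then $\Phi_e(\cdot)v$ is a holomorphic $\cV$-valued function on the half-plane $\{\im<\pi+\beta\}$.
\item[(V5)] $\Sigma\Phi_e=-\Phi_e\Sigma$ and $\Phi_e(\theta+\Lambda)=\chi_e\Sigma\Phi_e(\theta)$, where $|\chi_e|=1$ and $\chi_e\chi_{\bar e}=-1$.
\item[(V6)] Let $w$ act as $w_a$ on $\cV_a$. A positive multiple $\Omega$ of $w^{1/2}\e^{-\pi K}$ satisfies $\tr\Omega^2=1$ and $S(\Omega^2)=\cc\Lambda/12+\mathcal O(\sqrt\Lambda)$.
\item[(V7)] A bounded operator $f$ with $\Phi_e(\theta)f=f\Phi_{\bar e}(\theta)^*$ for all $e$ and $\theta$ is a multiple of $\Omega$.
\end{enumerate}
\end{theorem}

Let $\cF\cong\cV\otimes\overline{\cV}$ be the space of Hilbert--Schmidt operators on $\cV$. For real rapidities we define the unit vector
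\begin{equation}\label{state}
\Omega_{(\theta_1,\dots,\theta_n)}\coloneqq\sum|e_1\dots e_n\rangle\otimes\Phi_{e_1}(\theta_1)\cdots\Phi_{e_n}(\theta_n)\,\Omega\ \in\ \cH_n\otimes\cF .
\end{equation}
By Corollary \ref{cor ground} below, the reduced states of $\Omega_{(0,\dots,0)}$ on the spaces $\cH_n$ define a ground state $\omega^\Lambda$ of $H^\Lambda$. It is the equal mixture of two ordered states, which belong to $\Sigma=\pm1$. In Case A it is invariant under conjugation of all spins by $\sigma^x$ or by $\sigma^z$, see the end of Appendix \ref{app V}. Hence it turns into an even ground state $\omega_{\Delta,\delta}$ of \eqref{fermions} with the same entropies.

\begin{theorem}\label{thm fermions}
Let $I\subset(-1,1)$ be compact. There are $\delta_0,C>0$ such that for $\Delta\in I$, $0<\delta\le\delta_0$ and $\ell\ge10$ the ground state $\omega_{\Delta,\delta}$ of $H_{\Delta,\delta}$ satisfies
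\[
\big|S(\ell)-\tfrac13L\big|\le C\sqrt L\,\ln L,\qquad L\coloneqq\ln\min\{\ell,\delta^{-\nu}\},\quad\nu\coloneqq\frac{\pi}{2\arccos\Delta}.
\]
Every weak limit point of $\omega_{\Delta,\delta}$ as $\delta\downarrow0$ is a ground state of $H_{\Delta,0}$ and satisfies
\[
\big|S(\ell)-\tfrac13\ln\ell\big|\le C\ln\ln\ell .
\]
\end{theorem}

\begin{theorem}\label{thm anyons}
Let $m\ge4$ be an integer. Every weak limit point as $\Lambda\to\infty$ of the states $\omega^\Lambda$ of Case B is a ground state of $H_m$ and satisfies
\[
S(\ell)=\frac13\Big(1-\frac6{m(m-1)}\Big)\ln\ell+\mathcal O(\ln\ln\ell).
\]
\end{theorem}

\begin{theorem}\label{thm Potts}
Let $\mathsf X$ and $\mathsf Z$ be the shift and clock matrices on $\C^3$. The critical Potts chain $H=-\sum_j(\mathsf X_j+\mathsf Z_j\mathsf Z_{j+1}^*+\textup{h.c.})$ has exactly one translation-invariant ground state, and in this state
\[
S(\ell)=\tfrac4{15}\ln\ell+\mathcal O(\ln\ln\ell).
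\]
\end{theorem}

Theorem \ref{thm Potts} is deduced from Theorem \ref{thm anyons} in Appendix \ref{app Potts}. The other two are consequences of one estimate, whose proof occupies Sections \ref{sec prelim} to \ref{sec upper}.

\begin{theorem}\label{thm main}
In both cases, for $\Lambda$ sufficiently large, $\ell\ge10$ and $L\coloneqq\min\{\ln\ell,\Lambda/2\}$, the state $\omega^\Lambda$ satisfies
\[
\Big|S(\ell)-\frac{\cc}3L\Big|\le C\Big(1+\frac L{\sqrt\Lambda}\Big)\ln L+C\varepsilon\,\ell L^3 .
\]
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm fermions} and \ref{thm anyons}]
In Case A we have $\varepsilon=0$, $L/\sqrt\Lambda\le\sqrt L$ and, by \eqref{parameters}, $\Lambda/2=\nu\ln(1/\delta)+\mathcal O(1)$. This gives the first claim. For the others we fix $\ell$ and let $\Lambda\to\infty$. The ground-state inequality and the entropy of a finite interval pass to weak limits.
\end{proof}

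\section{Preliminary results on the transfer operators}\label{sec prelim}

\subsection{Multisets of rapidities}

Let $\cF_{ab}\subset\cF$ consist of the operators from $\cV_b$ to $\cV_a$, and let $\cF_0\coloneqq\bigoplus_a\cF_{aa}$. On $\cF$ we define
\[
\lf_e(\theta)f\coloneqq\Phi_e(\theta)f,\qquad\rg_e(\theta)f\coloneqq f\Phi_{\bar e}(\theta)^*=s_e\,f\,\Phi_e(\theta+i\pi).
\]
The operators $\lf$ commute with the operators $\rg$ and $\rg^*$, and $\sum_e\lf_e^*\lf_e=\sum_e\rg_e^*\rg_e=1$. By (V3), both $\lf_{e_1}(\theta_1)\lf_{e_2}(\theta_2)$ and $\rg_{e_2}(\theta_2)\rg_{e_1}(\theta_1)$ are transformed by the unitary $R(\theta_1-\theta_2)$ when the rapidities are exchanged. The form of $\Omega$ gives
\begin{equation}\label{lr}
\lf_e(\theta)\Omega=\rg_e(\theta)\Omega .
\end{equation}
Hence, if we trace out $\cF$ and the first or the last edge in \eqref{state}, then we obtain the reduced state of the shorter sequence. A permutation of the rapidities changes \eqref{state} by a unitary on $\cH_n$. A common shift of all rapidities by $\theta$ changes it by the \emph{boost} $B(\theta)f\coloneqq\e^{-i\theta K}f\e^{i\theta K}$, which is unitary on $\cF$.

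Let $X$ be a finite multiset in the circle $\T\coloneqq\R/\Lambda\Z$. We choose real representatives of its points and list each of them \emph{twice}. Let $\Omega_X$ be the resulting vector \eqref{state} and $\rho_X$ its reduced state on $\cF$. By (V5) and the above, $\rho_X$ depends neither on the representatives nor on their order. We set
\[
S(X)\coloneqq S(\rho_X),\qquad S(X|Y)\coloneqq S(X+Y)-S(Y),
\]
where $+$ is the union of multisets. So $S(X)$ is also the entropy of the $2|X|$ edges. If $X_n$ consists of $n$ copies of the point $0$, then $S(2n)=S(X_n)$.

\begin{lemma}\label{lem SSA}
The function $S$ is invariant under rotations of $\T$, and
\begin{gather}
0\le S(X|Y+Y')\le S(X|Y),\qquad S(X)\le\cc\Lambda/6+C\sqrt\Lambda,\label{SSA}\\
\|\rho_{X+Y}-\rho_{X'+Y}\|_1\le\|\rho_X-\rho_{X'}\|_1 .\label{contraction}
\end{gather}
In particular, $S(X|Y)\le\sum_{\theta\in X}S(\theta|Y)$ and $\|\rho_{X+Y}-\rho_Y\|_1\le\sum_{\theta\in X}\|\rho_{Y+\theta}-\rho_Y\|_1$.
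\end{lemma}

\begin{proof}
Strong subadditivity for three consecutive blocks $X,Y,Y'$ gives $S(X|Y+Y')\le S(X|Y)$. So $j\mapsto S(Y+jX)$ is concave and non-negative, hence non-decreasing. By \eqref{lr} both marginals of $\rho_X$ on $\cV\otimes\overline\cV$ equal $\Omega^2$, so that $S(X)\le2S(\Omega^2)$. Finally, $\rho_{X+Y}$ is the image of $\rho_X$ under a quantum channel which depends only on $Y$.
\end{proof}

\subsection{The joint spectrum}

By (V1), both $f\mapsto(\lf_e(\theta)f)_e$ and $f\mapsto(\rg_e(\theta)f)_e$ are unitary maps from $\cF_0$ onto $\bigoplus_{e\colon a\to b}\cF_{ab}$. So the \emph{transfer operator}
\[
T(\theta)f\coloneqq\sum_e\rg_e(\theta)^*\lf_e(\theta)f=\sum_e\Phi_e(\theta)f\Phi_{\bar e}(\theta)
\]
is unitary on $\cF_0$. It fixes $\Omega$, and $T(\theta)=B(\theta)T(0)B(-\theta)$. For bounded operators $A$ on $\cF$ which preserve each $\cF_{ab}$ we put
\[
\alpha_\theta(A)\coloneqq\sum_e\lf_e(\theta)^*A\,\lf_e(\theta),\qquad\alpha'_\theta(A)\coloneqq\sum_e\rg_e(\theta)^*A\,\rg_e(\theta).
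\]
The exchange relations show that all $T(\theta)$ commute, and that all the maps $\alpha_\theta,\alpha'_{\theta'}$ commute. Moreover,
\begin{equation}\label{alpha}
\lf_e(\theta)\,\alpha_\theta(A)=A\,\lf_e(\theta),\qquad\text{and}\qquad\alpha_\theta(A)=T(\theta)^{-1}\alpha'_\theta(A)\,T(\theta)\ \text{ on }\cF_0 .
\end{equation}

\begin{proposition}\label{prop spectrum}
We may identify $\cF_0$ with a space $\mathrm L^2(\cX)$ on which each $T(\theta)$ is the multiplication by a function $t(\theta)$. At almost every point of $\cX$, $t$ is meromorphic in $\theta$, $t(\theta)t(\theta+i\pi)=1$, and $t=\e^{i\pp}$ on $\R$ with
\begin{equation}\label{p'}
\pp'(\theta)=-i\sum_b\frac1{\sinh(\theta-b)} .
\end{equation}
Here $b$ runs over a discrete $\Lambda$-periodic multiset in the strip $\beta\le\im b\le\pi-\beta$. The subspaces on which $t\equiv1$ and $t\equiv-1$ are $\C\Omega$ and $\C\Sigma\Omega$.
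\end{proposition}

\begin{proof}
By (V5), $T(\theta+\Lambda)f=T(\theta)(\Sigma f\Sigma)$. So $T$ has the period $2\Lambda$ and $T^2$ has the period $\Lambda$. The Fourier coefficients $T_n$ of $T$ are commuting normal operators, and we realise them as multiplications by functions $t_n$. Let $f=|v\rangle\langle v'|\in\cF_0$ with eigenvectors $v,v'$ of $K$. By (V2) and (V4), $T(\theta)f$ is holomorphic for $-\beta<\im\theta<\pi+\beta$. So its Fourier series converges absolutely in norm in this strip, and hence absolutely almost everywhere on $\cX$. Countably many such $f$ are total. Thus $t$ is almost everywhere holomorphic in the strip.

On $\R$ we have $|t|=1$, and (V2) gives $T(\theta+i\pi)=T(\theta)^*$. So $t(\theta)t(\theta+i\pi)=1$. This extends $t$ meromorphically and confines its zeros $b$ in the strip to $\beta\le\im b\le\pi-\beta$. The difference of $t'/t$ and $\sum_b1/\sinh(\theta-b)$ is entire, has the period $\Lambda$ and changes sign under $\theta\mapsto\theta+i\pi$. Hence it vanishes. The last claim follows from (V7) and $T(\theta)(\Sigma f)=-\Sigma\,T(\theta)f$.
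\end{proof}

Taking real parts in \eqref{p'}, we see that on $\R$ the function $\pp'$ lies between two positive multiples of $\sum_b\e^{-|\theta-\re b|}$. In particular,
\begin{equation}\label{Harnack}
0\le\pp'(\theta)\le C\e^{|\theta-\theta'|}\,\pp'(\theta'),\qquad\theta,\theta'\in\R .
\end{equation}

\begin{corollary}\label{cor ground}
The state $\omega^\Lambda$ is a ground state of $H^\Lambda$.
\end{corollary}

\begin{proof}
Consistency and translation invariance were shown after \eqref{lr}. For a local observable $O$ on $\cH_n$ let $\pi(O)\coloneqq\sum O_{\mathbf e\mathbf e'}\lf_{\mathbf e}^*\lf_{\mathbf e'}$, where $\lf_{\mathbf e}\coloneqq\lf_{e_1}(0)\cdots\lf_{e_n}(0)$. This is a representation with $\omega^\Lambda(O)=\langle\Omega,\pi(O)\Omega\rangle$. We may assume that $O$ acts trivially on the first two and the last two edges. We add an edge of rapidity $\theta$ at the left end, which does not change $\pi(O)$, and move it to the right end by (V3). Since $R(\theta)=1+i\theta h+\mathcal O(\theta^2)$, we obtain
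\[
\pi(O)=\alpha_\theta\big(\pi(O+i\theta[H^\Lambda,O])\big)+\mathcal O(\theta^2),
\]
where $[H^\Lambda,O]$ is formed on the same $n$ edges and the observable on the right is then moved one step closer to the right end. As $\alpha'_\theta$ fixes left multiplications, \eqref{alpha} yields
\[
T(0)^{-1}T(\theta)\pi(O)\Omega=\pi(O+i\theta[H^\Lambda,O])\Omega+\mathcal O(\theta^2).
\]
So $\pi([H^\Lambda,O])\Omega=\pp'(0)\pi(O)\Omega$, and $\pp'(0)\ge0$.
\end{proof}

\begin{corollary}\label{cor limit}
Let $\rho_\pm\coloneqq(1\pm\Sigma)\Omega^2$ and $\rho_\infty\coloneqq\frac12(\rho_+\otimes\bar\rho_++\rho_-\otimes\bar\rho_-)$. For fixed $\Lambda$ we have $\sup_Y\|\rho_{X_n+Y}-\rho_\infty\|_1\to0$ as $n\to\infty$, and $\liminf S(X_n)\ge\cc\Lambda/6-C\sqrt\Lambda$.
\end{corollary}

\begin{proof}
Let $Af=afb$, where $a,b\in\cF_0$ are matrix units in an eigenbasis of $K$. By \eqref{alpha}, $\tr\rho_{X_n}A=\langle\Omega b^*,T(i\pi)^{2n}a\Omega\rangle$. If $P$ projects onto the span of the orthonormal vectors $\Omega$ and $\Sigma\Omega$, then $\langle\Omega b^*,Pa\Omega\rangle=\tr\rho_\infty A$. The vectors $a\Omega$ and $\Omega b^*$ are eigenvectors of the boosts. So $\langle\Omega b^*,(T(\theta)^{2n}-P)a\Omega\rangle$ is a multiple of an exponential function of $\theta$ which does not depend on $n$. It tends to zero at $\theta=i\pi/2$, because $|t(i\pi/2)|<1$ unless $t$ is constant. Hence it tends to zero at $\theta=i\pi$.

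So $\rho_{X_n}\to\rho_\infty$ weakly, and in trace norm because the limit is a state. By \eqref{lr}, $\rho_\infty$ is fixed by the channel which adds $Y$. Finally, the entropy is lower semi-continuous and $S(\rho_\infty)=2S(\Omega^2)-\ln2$.
\end{proof}

\section{Norm estimates}\label{sec norm}

In this section we show that $\rho_X$ hardly changes when we add a point which is well surrounded by points of $X$. We shall need the optimal rate.

For $r\ge1$ let $\cX_r\subset\cX$ be the set on which $\sup_{[-r,r]}\pp'\le c_0$. We choose $c_0>0$ so small that on $\cX_r$ all zeros satisfy $|\re b|\ge r+1$, and that the function
\[
\varphi(\theta)\coloneqq-\frac i2\int_\theta^{\theta+i\pi}\pp'\qquad\text{satisfies}\qquad|\varphi(\theta)|\le\e^{|\re\theta|-r}\quad\text{for }|\re\theta|\le r .
\]
This is possible by \eqref{p'}. We have $\varphi'=i\pp'$ and $\varphi(\theta+i\pi)=-\varphi(\theta)$. Therefore $t=\pm\e^\varphi$, and according to the sign we split $\cX_r$ into $\cX_r^+$ and $\cX_r^-$.

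Let $J_\theta\coloneqq\sum_es_e\,\lf_e(\theta)\lf_{\bar e}(\theta)$, and let $j_0\coloneqq\langle\Omega,J_\theta\Omega\rangle$, which does not depend on $\theta$.

\begin{lemma}\label{soft}
For large $\Lambda$ we have $j_0\ne0$. Define $v_\theta,v_\theta'\perp\Omega$ by $J_\theta\Omega=j_0(\Omega+v_\theta)$ and $J_\theta^*\Omega=\bar j_0(\Omega+v'_\theta)$. For $1\le r\le\Lambda/2$ and $v\in\{v_0,v_0'\}$,
\[
\|1_{\cX_r^+}v\|\le C(r\e^{-r}+\varepsilon),\qquad\|1_{\cX_r^-}v\|\le C(r\e^{-r/2}+\varepsilon).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: A difference equation.} Let $\mathcal D\coloneqq\{-\pi\le\im\theta_2\le\im\theta_1\le\pi\}$, and $a_j\coloneqq\max\{0,-\im\theta_j/\pi\}$. Up to a bounded scalar factor, the matrix $\Phi_{e_1}(\theta_1)\Phi_{e_2}(\theta_2)\Omega$ equals
\[
\Omega^{a_1}\,\Phi_{e_1}(\theta_1+i\pi a_1)\,\Omega^{a_2-a_1}\,\Phi_{e_2}(\theta_2+i\pi a_2)\,\Omega^{1-a_2}.
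\]
By (V1), (V2) and the three-lines theorem, $\|\Phi_e(\theta)\|\le C$ for $0\le\im\theta\le\pi$. So by H\"older's inequality this matrix is bounded by $C$ in $\cF$ throughout $\mathcal D$. Thus
\[
G(\theta_1,\theta_2)\coloneqq\sum_es_e\,\Phi_e(\theta_1)\Phi_{\bar e}(\theta_2)\,\Omega\in\cF_0
\]
is bounded and weakly continuous on $\mathcal D$ and holomorphic inside. By (V1) and (V2),
\[
G(0,0)=J_0\Omega,\qquad G(i\pi,i\pi)=J_0^*\Omega,\qquad G(\theta+i\pi,\theta)=\Omega .
\]
Applying $T(\theta_1)\lf_e(\theta_1)^*=\rg_e(\theta_1)^*$ to $\Phi_e(\theta_2)\Omega$ and summing over $e$, we get
\begin{equation}\label{cyclic}
T(\theta_1)\,G(\theta_1+i\pi,\theta_2)=G(\theta_2,\theta_1-i\pi),\qquad\theta_1\in\R .
\end{equation}

\emph{Step 2: Removing the multiplier.} We fix the sign $\pm$ and put $r'\coloneqq r-\ln r$. On $\cX_r^\pm$ the function $\chi(\theta)\coloneqq\exp(\theta\varphi(\theta)/2\pi i)$ and its inverse are bounded by $C$ for $|\re\theta|\le r'$, $|\im\theta|\le\pi$. Also $t(\theta)\chi(\theta+i\pi)=\pm\chi(\theta-i\pi)$. For $|\re\theta_j|\le r'$ and $\eta\coloneqq\theta_1-\theta_2$ we set
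\[
F(\theta_1,\theta_2)\coloneqq\frac{1_{\cX_r^\pm}}{\chi(\theta_1)\chi(\theta_2)}\Big(\frac{G(\theta_1,\theta_2)}{g(\eta)}-\Omega\Big).
\]
By (R3) and (V3) we have $\|F\|\le C\e^{|\re\eta|/4}$, $F=0$ at $\eta=i\pi$, and
\begin{equation}\label{almost even}
\|F(\theta_1,\theta_2)-F(\theta_2,\theta_1)\|\le C\varepsilon|\eta|\,\e^{3|\eta|/8}\qquad\text{for real }\eta .
\end{equation}
Equation \eqref{cyclic} becomes $F(\theta_1+i\pi,\theta_2)=\pm F(\theta_2,\theta_1-i\pi)$. Now $\mathcal D$ is a fundamental domain for the map $(\theta_1,\theta_2)\mapsto(\theta_2,\theta_1-2\pi i)$ on the set $\{0\le\im\eta\le2\pi\}$. So by Morera's theorem $F$ extends holomorphically to this set, with the same bound, and $F(\theta_2,\theta_1-2\pi i)=\pm F(\theta_1,\theta_2)$. In particular, $F$ has the period $2\pi i$ in the centre $(\theta_1+\theta_2)/2$. Let $F_0(\eta)$ be its mean over the centres in $i[0,2\pi]$. The function $F(\theta,\theta)$ is periodic and bounded for $|\re\theta|\le r'$, so its Fourier series gives
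\begin{equation}\label{centre}
\|F(\theta,\theta)-F_0(0)\|\le C\e^{-r'},\qquad\theta\in i\R .
\end{equation}

\emph{Step 3: The mean value.} The function $F_0$ is holomorphic in the rectangle $|\re\eta|\le2r'$, $0\le\im\eta\le2\pi$. It satisfies $F_0(2\pi i-\eta)=\pm F_0(\eta)$ and $F_0(i\pi)=0$. Let $k_+(\eta)\coloneqq1/\sinh\eta$ and $k_-(\eta)\coloneqq1/(2\sinh(\eta/2))$. We integrate $k_\pm F_0$ along the boundary of the rectangle, indented at $0$ and $2\pi i$. There is no pole inside, and the two indentations contribute $-2\pi iF_0(0)$ in the limit. The horizontal sides together give
\[
\int_{-2r'}^{2r'}k_\pm(\eta)\big(F_0(\eta)-F_0(-\eta)\big)\dd\eta=\mathcal O(\varepsilon)
\]
by \eqref{almost even}. The vertical sides give $\mathcal O(\e^{-2r'+r'/2})$ for the sign $+$ and $\mathcal O(\e^{-r'+r'/2})$ for the sign $-$.

With \eqref{centre} this proves the claimed bounds for $J_0\Omega/g(0)-\Omega$ and $J_0^*\Omega/g(0)-\Omega$ in place of $v$. The choice $r=\Lambda/2$ shows that $|j_0/g(0)-1|\le1/2$ for large $\Lambda$. It remains to project onto the orthogonal complement of $\Omega$.
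\end{proof}

The next lemma turns bounds in $\cF_0$ into trace-norm bounds, with no loss depending on $\Lambda$.

\begin{lemma}\label{filter}
Let $X=\{\theta_1,\dots,\theta_n\}$, and let $Q$ be a convex combination of the operators $T^j\coloneqq\prod_iT(\theta_i)^{j_i}$, $j\in\{0,1\}^n$. Then
\[
\|\rho_{X+\theta}-\rho_X\|_1\le\|Qv_\theta\|+\|Qv'_\theta\| .
\]
\end{lemma}

\begin{proof}
The states in question preserve each $\cF_{ab}$. Let $A$ do the same, with $\|A\|\le1$, and put $A_j\coloneqq\prod_i\alpha_{\theta_i}^{1+j_i}(\alpha'_{\theta_i})^{1-j_i}(A)$. By \eqref{lr},
\[
\tr\rho_XA=\langle\Omega,A_0\Omega\rangle,\qquad\tr\rho_{X+\theta}A=\langle\Omega,\alpha_\theta^2(A_0)\Omega\rangle .
\]
By \eqref{alpha} we have $J_\theta\,\alpha_\theta^2(A_j)=A_jJ_\theta$. On $\cF_0$ we also have $A_j=T^{-j}A_0T^j$ and $\alpha_\theta^2(A_j)=T^{-j}\alpha_\theta^2(A_0)T^j$. Taking the expectation in $\Omega$ we find
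\[
\langle T^jJ_\theta^*\Omega,\alpha_\theta^2(A_0)\Omega\rangle=\langle A_0^*\Omega,T^jJ_\theta\Omega\rangle .
\]
We average over $j$ and divide by $j_0$. The result is $\langle\Omega+Qv'_\theta,\alpha_\theta^2(A_0)\Omega\rangle=\langle A_0^*\Omega,\Omega+Qv_\theta\rangle$, and the claim follows.
\end{proof}

We apply this first to random multisets.

\begin{proposition}\label{prop Poisson}
There is a constant $C_0$ with the following property. Let $r\ge1$ and $\theta\in\T$. Let $W$ be a Poisson process on $\T$ whose intensity is at least $C_0r$ at all points within distance $r$ of $\theta$. Then
\[
\E\|\rho_{W+\theta}-\rho_W\|_1+\E\,S(\theta|W)\le C\min\big\{\e^{-cr},\,r^3(\e^{-r}+\varepsilon)\big\}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem SSA} we may assume that $\theta=0$ and that the intensity is $C_0r$ on $[-r_1,r_1]$, $r_1\coloneqq\min\{r,\Lambda/2\}$, and zero elsewhere. For $Q\coloneqq\prod_{\theta'\in W}\frac12(1+T(\theta'))$ we have, pointwise on $\cX$,
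\[
\E|Q|^2=\exp\Big(-C_0r\int_{-r_1}^{r_1}\sin^2(\pp/2)\Big).
\]
Outside $\cX_{r_1}^+$ the integral is at least $c$. On $\cX_{r_1}^-$ this holds because $|\varphi|\le1$. Outside $\cX_{r_1}$ there is a unit interval $I\subset[-r_1,r_1]$ with $a\coloneqq\max_I\pp'>c_0$. By \eqref{Harnack}, $\pp(I)$ has length at least $ca$, and so $\int_I\sin^2(\pp/2)\ge a^{-1}\int_{\pp(I)}\sin^2(p/2)\dd p\ge c$.

We choose $C_0$ such that $\E|Q|^2\le\e^{-2r}$ outside $\cX_{r_1}^+$. Let $\epsilon\coloneqq\|\rho_{W+0}-\rho_W\|_1$. For $r\le\Lambda/2$, Lemmas \ref{soft} and \ref{filter} give $\E\epsilon\le C(r\e^{-r}+\varepsilon)$, and here $\varepsilon\le C\e^{-cr}$. For $r>\Lambda/2$ there are no zeros at all on $\cX^+_{r_1}$. So $v_0$ and $v_0'$ vanish there, and $\E\epsilon\le C\e^{-r}$. In both cases we used $\|v_0\|,\|v'_0\|\le C$.

The two states have rank at most $C^{|W|+1}$. Hence \eqref{AFW} yields $S(0|W)\le C(|W|+1)\epsilon+\epsilon\ln(6/\epsilon)$. We take the expectation, using $\E[|W|;|W|>Cr^2]\le C\e^{-r}$ for the first term and Jensen's inequality for the second.
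\end{proof}

Our second application shows that $n$ coinciding points reach out to the distance $\ln n$.

\begin{proposition}\label{prop homogeneous}
Let $1\le r\le\Lambda/2$ and $1\le M\le\ln(3n)-2r$. Then
\[
\int_{-M}^M\|\rho_{X_n+\theta}-\rho_{X_n}\|_1\dd\theta\le CM\e^{-cr}.
\]
\end{proposition}

\begin{proof}
Let $Q(t)\coloneqq\frac1n\sum_{j=1}^nt^j$. We use Lemma \ref{filter} with $Q(T(0))$. A boost gives $\|Q(T(0))v_\theta\|=\|Q(T(-\theta))v_0\|$, and likewise for $v'$. The part of $v_0$ on $\cX_r$ has norm at most $C\e^{-cr}$ by Lemma \ref{soft}. Outside $\cX_r$ we have $\pp'\ge c\,\e^{-r-M}$ on $[-M,M]$ by \eqref{Harnack}. The mean of $|Q|^2$ over the unit circle is $1/n$. So for every unit interval $I\subset[-M,M]$,
\[
\int_I|Q(\e^{i\pp})|^2\le\frac{\max_I\pp'+2\pi}{n\min_I\pp'}\le\frac Cn\big(1+\e^{r+M}\big)\le C\e^{-r}.
\]
We conclude with Fubini's theorem and the Cauchy--Schwarz inequality.
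\end{proof}

\section{Proof of the lower bound in Theorem \ref{thm main}}

For $0\le M\le\Lambda$ let $\mathsf S(M,r)\coloneqq\E\,S(W)$, where $W$ is a Poisson process of intensity $C_0r$ on an arc of length $M$.

\begin{lemma}\label{arc lower}
For $r\ge1$ we have $\mathsf S(M,r)\ge M\big(\cc/6-C\Lambda^{-1/2}-C\e^{-cr}\big)$.
\end{lemma}

\begin{proof}
By \eqref{SSA} and rotation invariance, $\mathsf S(\cdot,r)$ is concave and vanishes at $0$. So it suffices to consider $M=\Lambda$. Lemma \ref{lem SSA} and Proposition \ref{prop Poisson} give
\[
\mathsf S(\Lambda,r+1)-\mathsf S(\Lambda,r)\le C\Lambda\e^{-cr},\qquad S(X_n)\le\mathsf S(\Lambda,r)+Cn\e^{-cr}.
\]
By the second inequality and Corollary \ref{cor limit}, $\lim_{r\to\infty}\mathsf S(\Lambda,r)\ge\cc\Lambda/6-C\sqrt\Lambda$. We now sum the first inequality over $r,r+1,\dots$
\end{proof}

\begin{proof}[Proof of the lower bound]
Since $|S(\ell+1)-S(\ell)|\le C$, we may assume that $\ell=2n$ and that $L$ is large. Let $r\coloneqq C_1\ln L$ with a large constant $C_1$, and $M\coloneqq L-2r$. Let $W'$ be a Poisson process of intensity $C_0r$ on $[-M,M]$. By Lemma \ref{lem SSA} and Proposition \ref{prop homogeneous},
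\[
\E\|\rho_{X_n+W'}-\rho_{X_n}\|_1\le CrL\e^{-cr}\le L^{-4}.
\]
Consider the state obtained from $\rho_Y$ by the isometry which splits off two edges of rapidity $\theta$. The conditional entropy of these edges given $\cF$ is $-S(\theta|Y)$. So \eqref{AFW} applies with a bounded dimension. For $|\theta|\le M-r$ it gives, together with Proposition \ref{prop Poisson},
\[
S(\theta|X_n)\le\E\,S(\theta|X_n+W')+CL^{-2}\le CL^{-2}.
\]
Let $W$ be a Poisson process of intensity $C_0r$ on $[-M+r,M-r]$. Then $\E\,S(W|X_n)\le C$, and therefore $S(X_n)\ge\mathsf S(2L-6r,r)-C$. Lemma \ref{arc lower} completes the proof.
\end{proof}

\section{Proof of the upper bound in Theorem \ref{thm main}}\label{sec upper}

Here we need that the entropy is almost additive over distant arcs. We first observe that distant blocks pass through each other at little cost.

\begin{lemma}\label{crossing}
Let $X$ lie in an arc which contains no point of $Y$. Consider a vector \eqref{state} in which $X$ and $Y$ form adjacent blocks of edges, and a subsystem which contains one of these blocks and is disjoint from the other. If the two blocks are exchanged, then the entropy of the subsystem changes by at most
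\[
C\ln(2+|X|)+C|X|\sum_{\theta\in X,\,\theta'\in Y}\e^{-c\dist(\theta,\theta')}.
\]
\end{lemma}

\begin{proof}
By purity we may assume that the subsystem consists of $X$ and of a part $Z$ which is not affected by the exchange. We choose representatives with $0<\theta-\theta'<\Lambda$ for all $\theta\in X$, $\theta'\in Y$. By (V5) this changes the vector only by unitaries on single edges. The exchange of $(X,Y)$ into $(Y,X)$ is a product of matrices $R(\theta-\theta')$. We replace each of them by $\kappa R_\infty$. By (R2) and \eqref{AFW} this changes the conditional entropy of $X$ given $Z$ by no more than the stated amount.

Let $\mathcal U$ be the resulting product of matrices $R_\infty$, followed by the flip of the two tensor factors. This is a partial isometry on $\cH_{2|X|}\otimes\cH_{2|Y|}$, equal to zero on pairs of paths which do not join up. By the braid relation it commutes with the copies of $R_\infty$ on the first factor. So it lies in $\mathcal N\otimes\mathcal B(\cH_{2|Y|})$, where $\mathcal N$ is the commutant in (R2). By the structure of finite-dimensional $*$-algebras, $\cH_{2|X|}$ embeds into a product $\cH'\otimes\cH''$ with $\dim\cH'\le\dim\mathcal N$ such that $\mathcal N$ acts on $\cH'$ only. Then $\mathcal U$ does not change the state of $\cH''$ and $Z$. Hence it changes the entropy of $X$ and $Z$ by at most $2\ln\dim\cH'$.
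\end{proof}

\begin{proposition}\label{arc upper}
Let $2\le M\le\sqrt\Lambda$, and let $X$ lie in an arc $I$ of length $M$, with $|X|\le M^5$. Then
\[
S(X)\le\cc M/6+C\ln M .
\]
\end{proposition}

\begin{proof}
We may assume that $M$ is large. Let $d\coloneqq C_2\ln M$ with a large constant $C_2$. We place $k\coloneqq\lfloor\Lambda/(M+2d)\rfloor$ rotated copies of $I$ and $X$ on $\T$, at mutual distances at least $2d$. We claim that
\begin{equation}\label{additive}
S(X+Y)\ge S(X)+S(Y)-C\ln M
\end{equation}
if $Y$ is a union of other copies. Given this, \eqref{SSA} yields $k(S(X)-C\ln M)\le\cc\Lambda/6+C\sqrt\Lambda$. Since $\Lambda/k\le M+2d+C$ and $\sqrt\Lambda/k\le C$, the proposition follows.

To prove \eqref{additive} we separate $X$ from $Y$ by a buffer. Let $b(\theta)\coloneqq C_3\ln(M+\dist(\theta,I))$ with a large constant $C_3$. This function is $1$-Lipschitz. Let $W^{(0)}\subset W^{(1)}\subset\dots$ be Poisson processes on $\T$ with the intensities $C_0(b+j)$, and $W\coloneqq W^{(0)}$. Proposition \ref{prop Poisson} applies to $W^{(j)}$ at the point $\theta$ with $r=(b(\theta)+j)/2$. Together with Corollary \ref{cor limit} it shows that $\E\|\rho_{W^{(j)}}-\rho_\infty\|_1\to0$ as $j\to\infty$. Summing the increments we find
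\begin{equation}\label{buffer}
\E\|\rho_W-\rho_\infty\|_1\le C\sum_{j\ge0}\int_\T\e^{-c(b(\theta)+j)}\dd\theta\le M^{-5}.
\end{equation}

Consider the vector \eqref{state} for the sequence of blocks $(X,W,Y)$. By \eqref{lr}, the joint state of the blocks $X$ and $Y$ arises from $\rho_W$ by a product of two channels, one on $\cV$ and one on $\overline\cV$. This product maps $\rho_\infty$ to a mixture of two product states with the same marginals, whose mutual information is at most $\ln2$. By \eqref{AFW} and \eqref{buffer}, the expected joint entropy of the two blocks is at least $S(X)+S(Y)-C$.

It remains to compare this entropy with $S(X+Y)$. Let $W_1$ be the part of $W$ within distance $d$ of $I$, and $W_2$ the rest. The joint entropy of the blocks $X$ and $Y$ equals $S(X+Y)$ in the sequence $(X,Y,W_1)$. We pass to $(X,W_1,Y)$ by exchanging $W_1$ and $Y$. We then pass to $(W_2,X,W_1,Y)$, which does not change the state of the two blocks. Finally, we exchange $X$ and $W_2$ and reach $(X,W,Y)$. We apply Lemma \ref{crossing} to both exchanges, with $W_1$ and $X$, respectively, as the block which lies in an arc. All distances involved are at least $d$. So the expected total change is at most $C\ln M+CM^{C}\e^{-cd}\le C\ln M$.
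\end{proof}

\begin{proof}[Proof of the upper bound]
Again let $\ell=2n$ and let $L$ be large. We put $r\coloneqq L+3\ln L$. If $r\ge\Lambda/2$, then the claim follows from \eqref{SSA}. Otherwise $L=\ln\ell$, and we let $W$ be a Poisson process of intensity $C_0r$ on $[-r,r]$. By Proposition \ref{prop Poisson},
\[
\E\,S(X_n|W)\le Cnr^3(\e^{-r}+\varepsilon)\le C(1+\varepsilon\ell L^3).
\]
By Markov's inequality there is a realisation of $W$ which satisfies such a bound as well as $|W|\le Cr^2$. We cut $[-r,r]$ into $k\coloneqq\lceil2r/\sqrt\Lambda\rceil$ intervals of equal length $M$. Then $\sqrt r/2\le M\le\sqrt\Lambda$, and so $|W|\le M^5$. Subadditivity and Proposition \ref{arc upper} give
\[
S(X_n)\le S(W)+S(X_n|W)\le\frac{\cc}3\,r+Ck\ln L+C\varepsilon\ell L^3 .
\]
This completes the proof of Theorem \ref{thm main}.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop R}}\label{app R}

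By Jacobi's imaginary transformation, $[u]$ is a constant multiple of $x^{u^2/m-u}(x^{2u};y^2)(y^2x^{-2u};y^2)$. With the analogous formulas for the other theta functions, \eqref{RA} becomes
\begin{equation}\label{factorisation}
R=\phi(1/z)\,z^{P_2+P_3}\,\phi(z)^{-1},\qquad\phi\coloneqq\sum_j\phi_jP_j,
\end{equation}
where
\[
\phi_{1,4}(z)\coloneqq\psi(z)\frac{(\pm y^2z/x;y^2)}{(\pm xz;y^2)},\qquad\phi_{2,3}(z)\coloneqq\psi(z)\frac{(\pm yz/x;y^2)}{(\pm xyz;y^2)} .
\]
From \eqref{kappa} we get $\psi(z)\psi(xz)=(x^2z^2;y^2)/(y^2z^2;y^2)$, and hence
\begin{equation}\label{kappa crossing}
\kappa(\theta)\kappa(\theta-i\pi)=[1-u]/[u].
\end{equation}

\emph{Proof of (R1).} In Case A each $\phi_j$ has real Taylor coefficients, has no zeros in the closed unit disc, and is holomorphic for $|z|<x^{-\min\{2,m\}}$. Moreover, $\phi_1(1/x)=2\phi_1(x)$, while the other three functions vanish at $1/x$. In Case B the matrix $R$ is symmetric and real for real $u$, and $R(\theta)R(-\theta)=1$ by the addition formula for $\vartheta_1$. The function $\kappa$ is holomorphic for $0\le\im\theta<2\pi$. By \eqref{kappa crossing} it cancels the zeros of $[1-u]$ there, and $\kappa/[1-u]=1/[1]$ at $u=1$.

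\emph{Proof of (R2).} We keep the leading terms of the theta series. In Case A this gives $R_\infty=\e^{i\gamma}(P_2-P_1)+P_3+P_4$. After conjugation of every second spin by $\sigma^z$ this is the transposition of two spins times $\exp(i\gamma(1-\sigma^x\otimes\sigma^x)/2)$. So it satisfies the braid relation. In the eigenbasis of $\sigma^x$, an element of the commutant is determined by one entry for each orbit of the symmetric group on pairs of basis vectors. There are at most $(n+1)^3$ orbits.

In Case B we get $R_\infty=1-\e^{i\gamma}E$, with $E$ as in \eqref{anyons}. The Temperley--Lieb algebra acts on $\cH_n$ with at most $m$ irreducible constituents, each of multiplicity at most $m^2$, see \cite{GHJ}.

\emph{Proof of (R3).} For real $c_n$ and $a\le0$ we put $v\coloneqq\lambda(\theta-i\pi)/\pi$ and
\[
f(z)\coloneqq\exp\sum_{n\ge1}c_nz^n,\qquad\ln g(\theta)\coloneqq\frac{av^2}{4\lambda}-\sum_{n\ge1}c_n\frac{1-\cos nv}{\sinh n\lambda}.
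\]
Suppose that $|c_n|\le x^n/n$. Then $g$ is holomorphic for $|\im v|<2\lambda$ and even in $v$, $g(i\pi)=1$, and $g(-\theta)/g(\theta)=z^af(1/z)/f(z)$. For $|\im v|\le\lambda$ the real part of the series differs from its value at $\re v$ by at most $\sum_nn^{-1}x^n\tanh(n\lambda/2)\le1/2$. Hence
\begin{equation}\label{g bound}
\ln|g(\theta)|\ge-\frac12-\frac1\lambda\Big(\frac{|a|(\re v)^2}4+\sum_{n\colon c_n>0}\frac{1-\cos(n\re v)}{n^2}\Big).
\end{equation}

In Case A we take $f=\phi_1$ and $a=0$, so that $\varepsilon=0$. With $b\coloneqq n\lambda/2$ we find
\[
nc_n=\frac{\sinh2(m-1)b}{\sinh2mb}\times\begin{cases}1&\text{for odd }n,\\-\tanh(b)\tanh((m-1)b)&\text{for even }n.\end{cases}
\]
In Case B we take $f(z)=\psi(z)(y^2z^2/x^2;y^2)/(x^2z^2;y^2)$ and $a=3/m-1$. Then $g(-\theta)/g(\theta)=\kappa(\theta)[1+u]/[1-u]$. Now $c_n=0$ for odd $n$, and $nc_n=\sinh((m-3)b)/(\cosh b\sinh mb)$ for even $n$.

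In both cases $|c_n|\le x^n/n$. For real $|v|\le\pi$ the sum of $(1-\cos nv)/n^2$ over the odd $n$ is $\pi|v|/4$, and over the even $n$ it is $\pi|v|/4-v^2/4$. So \eqref{g bound} is the required lower bound.

It remains to bound the error in Case B. If $[\,\cdot\,]$ is replaced by $\sin(\gamma\,\cdot)$, then $R/\kappa=1+\frac{[u]}{[1-u]}ss^*$, and $s^*R/\kappa=\frac{[1+u]}{[1-u]}s^*$ exactly. So the true difference of these two expressions is $\mathcal O(\e^{-\Lambda/m})$ for $|\re\theta|\le\Lambda/2$ and $|\im\theta|\le1$. It is holomorphic there, vanishes at $0$ and is bounded on $\R$. This gives (R3). \qed

\section{Proof of Theorem \ref{thm V}}\label{app V}

\subsection{From formal series to bounded operators}

We write $\zeta\coloneqq\e^{-i\lambda\theta/\pi}$, so that $z=\zeta_2/\zeta_1$ belongs to $\theta_1-\theta_2$. Suppose we are given an inner product space which is the orthogonal sum of finite-dimensional spaces labelled by a height $a$ and a degree $D\in\{0,1,\dots\}$. Suppose we are also given real numbers $\mu_a$ and formal series
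\[
\Phi_e(\theta)=\zeta^{\mu_a-\mu_b}\sum_{n\in\Z}\Phi_{e,n}\zeta^n,\qquad e\colon a\to b,
\]
whose \emph{modes} $\Phi_{e,n}$ map height $b$ to height $a$ and raise $D$ by $n$. Let $K\coloneqq\frac\lambda\pi(D+\mu_a)$. We call a vector \emph{singular} if it is annihilated by all modes with $n<0$.

\begin{lemma}\label{formal}
Assume that
\begin{enumerate}
\item[(a)] (V2) holds as an identity of formal series;
\item[(b)] the matrix elements of $\Phi(\theta_1)\Phi(\theta_2)$ converge for $z\neq0$ near the closed unit disc and satisfy (V3);
\item[(c)] $s^*\Phi(\theta+i\pi)\Phi(\theta)=1$;
\item[(d)] the singular vectors are spanned by two vectors $u_0,u_1$ of degree zero, on whose span two of the zero modes act as non-zero multiples of the two off-diagonal matrix units.
\end{enumerate}
Then the modes generate the space from $u_0$, and (V1)--(V4) and (V7) hold on its completion.
\end{lemma}

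\begin{proof}
By (b) and (R1) the matrix elements continue holomorphically to $\im(\theta_2-\theta_1)<\pi+2\beta$, so the series converge there. By (a), $\|\Phi_e(\theta)v\|^2$ is such a matrix element with $\theta_1=\bar\theta+i\pi$ and $\theta_2=\theta$. This is (V4). From (c) and $R(i\pi)=ss^*$ we get $\Phi(\theta)\Phi(\theta+i\pi)=s$. With (a), this and (c) are the two relations (V1). In particular the operators are bounded.

The orthogonal complement of the space generated by $u_0$ is graded and invariant under the modes. A vector of least degree in it would be singular, so it is zero. An operator $f$ as in (V7) commutes with each mode up to a non-zero factor, and so does $\Omega$. By (d), $f$ preserves the singular vectors and agrees on them with a multiple of $\Omega$. The kernel of the difference is invariant under the modes, hence it is the whole space.
\end{proof}

\subsection{The trigonometric vertex operators}

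Let $q\coloneqq-x$. We use the algebra $U=U_q(\widehat{\mathfrak{sl}}_2)$ with generators $e_j,f_j,t_j$, $j=0,1$, and with the coproduct of \cite{JM}, that is, $e_j\mapsto e_j\otimes1+t_j\otimes e_j$ and $f_j\mapsto f_j\otimes t_j^{-1}+1\otimes f_j$. Modules are graded so that $f_j$ raises and $e_j$ lowers the degree $D$ by one. On $V\coloneqq\C^2[\zeta^{\pm1}]$, where $\deg\zeta=-1$, we have $e_1=\zeta\sigma^+$, $f_1=\zeta^{-1}\sigma^-$ and $t_1=q^{\sigma^z}$. The involution $\tau$ which exchanges the indices $0$ and $1$ acts on $V$ as $\sigma^x$.

We quote the following facts from \cite{DFJMN,JM}. Let $\cV^0$ be the direct sum of the two irreducible highest-weight modules of level one, with highest-weight vectors $u_0,u_1$, where $t_iu_i=qu_i$. Let $\Sigma=(-1)^i$ on the $i$th summand. Each summand has the graded dimension
\begin{equation}\label{character}
\tr\e^{-bD}=\prod_{n\ge1}(1+\e^{-bn}),
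\end{equation}
as for $q=1$. There is a homomorphism $\Phi^0$ from $\cV^0$ to the completion of $\cV^0\otimes V$, with components $\Phi^0_\pm(\theta)$, which exchanges the summands and commutes with $\tau$. The coefficient of $u_0$ in $\Phi^0_+u_1$ is positive, and $\Phi^0_\pm(\theta+\Lambda)=\pm\Sigma\Phi^0_\pm(\theta)$. It satisfies (b) and (c) of Lemma \ref{formal} for the matrix $R^0$ which is given by \eqref{factorisation} with $y=0$. Finally, $R^0$ combined with the exchange of $\zeta_1$ and $\zeta_2$ commutes with the action of $U$ on $V\otimes V$.

Consider the anti-linear anti-involution $e_j^\dagger=qt_jf_j$, $f_j^\dagger=qt_j^{-1}e_j$, $t_j^\dagger=t_j$. It is compatible with the coproduct.

\begin{lemma}\label{trig}
The contravariant Hermitian form on $\cV^0$ with $\|u_i\|=1$ is positive definite, and $\Phi^0$ satisfies (a) and (d).
\end{lemma}

\begin{proof}
With the Cartan matrix $(a_{ij})$ we have $f_i^\dagger f_j=q^{a_{ij}}f_jf_i^\dagger+\delta_{ij}(1-t_i^{-2})/(1-q^{-2})$. So the Gram matrix of the vectors $f_{j_1}\cdots f_{j_n}u_i$ is a continuous function of $q^2\in(0,1]$. Its rank is constant by \eqref{character}, and at $q^2=1$ it is positive semi-definite \cite[Theorem 11.7]{Kac}. Hence it is so throughout.

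The components of a homomorphism into a tensor product with $V$ are characterised by $\Phi_\pm t_1=q^{\pm1}t_1\Phi_\pm$,
\begin{equation}\label{intertwining}
\begin{aligned}
\Phi_-e_1&=e_1\Phi_-,&\quad\Phi_+e_1&=e_1\Phi_++\zeta t_1\Phi_-,\\
\Phi_+f_1&=q^{-1}f_1\Phi_+,&\Phi_-f_1&=qf_1\Phi_-+\zeta^{-1}\Phi_+,
\end{aligned}
\end{equation}
and the same relations with the indices $1,\pm$ replaced by $0,\mp$. Taking adjoints, we see that $\Phi_\mp(\bar\theta+i\pi)^\dagger$ satisfies these relations as well. Between irreducible highest-weight modules they determine $\Phi$ from its matrix elements between the highest-weight vectors. This proves (a).

By \eqref{intertwining} the $e_j$ preserve the singular vectors. If there were one of positive degree, then by irreducibility there would be one of degree one. But $f_iu_i$ is not singular, by the last relation in \eqref{intertwining}. This proves (d).
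\end{proof}

In both cases we shall find
\begin{equation}\label{Cardy}
\ln\tr\e^{-bD}=\frac{\pi^2\cc}{12b}+\mathcal O(1),\qquad b\downarrow0 .
\end{equation}
This implies (V6). Indeed, $\Omega^2$ is proportional to $\e^{-2\lambda D}$ times weights whose ratios are bounded. By convexity in $b$, the mean of $2\lambda D$ in this state is $\cc\Lambda/24+\mathcal O(\sqrt\Lambda)$, and \eqref{Cardy} contributes another $\cc\Lambda/24$ to the entropy.

\subsection{Case B}

We use the coset construction of \cite{JMO}. As $q$ is transcendental, integrable highest-weight modules have their classical characters and their tensor products are completely reducible. Let $N$ be the irreducible module of level $m-3$ whose highest-weight vector $v$ satisfies $t_1v=v$. Let $N_a$ be the one of level $m-2$ with $t_1v_a=q^{a-1}v_a$. These modules embed into tensor powers of $\cV^0$ and so carry positive definite forms. We define $\cV_a$ by
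\begin{equation}\label{coset}
N\otimes\cV^0=\bigoplus_{a=1}^{m-1}\cV_a\otimes N_a .
\end{equation}
It inherits $D$, $\Sigma$ and an inner product. By the Weyl--Kac formula, a module of level $k-2$ has the graded dimension
\[
\frac{(p^a;p^k)(p^{k-a};p^k)(p^k;p^k)}{(p;p^2)^2(p^2;p^2)},\qquad p=\e^{-b}.
\]
Its logarithm is $\frac{\pi^2}{12b}(3-6/k)+\mathcal O(1)$. So \eqref{coset} gives \eqref{Cardy}.

We need the following results of \cite{FR,DJO}, see also \cite{JMO}. Let $\mu_a\coloneqq a(m-a)/2m$. A non-zero homomorphism from $N_b$ to the completion of $N_a\otimes V$ exists only if there is an edge $e\colon a\to b$. It is then unique up to a scalar function of $\zeta$. Let $\Psi^e(\theta)$ be the one whose highest matrix element is a constant times $\zeta^{\mu_b-\mu_a}$. Let $F(\theta_1,\theta_2)$ be the matrix which, for fixed end points, maps a path $e_1e_2$ to the highest matrix element of $\Psi^{e_1}(\theta_1)\Psi^{e_2}(\theta_2)$ in $\C^2\otimes\C^2$. It is holomorphic for $\im(\theta_2-\theta_1)<2\pi$ and injective for $\im(\theta_2-\theta_1)\le0$. For a suitable choice of the constants it satisfies the connection formula
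\begin{equation}\label{connection}
R^0(\theta_1-\theta_2)F(\theta_1,\theta_2)=F(\theta_2,\theta_1)R(\theta_1-\theta_2),
\end{equation}
with $R$ as in \eqref{RB}.

We define $\Phi_e$ by $1\otimes\Phi^0(\theta)=\sum_e\Phi_e(\theta)\otimes\Psi^e(\theta)$. Between highest-weight vectors this gives $\Phi^0(\theta_1)\Phi^0(\theta_2)=F(\theta_1,\theta_2)\,\Phi(\theta_1)\Phi(\theta_2)$. So (b) follows from \eqref{connection}. The uniqueness of $\Psi^e$ gives (V5). If a vector of $\cV_b$ is singular, then as a highest-weight vector in \eqref{coset} it is singular for $1\otimes\Phi^0$. By Lemma \ref{trig} it lies in the span of $v\otimes u_0$ and $v\otimes u_1$. This is (d).

By the remark after \eqref{intertwining}, $\Psi^e_\mp(\bar\theta+i\pi)^\dagger$ is a multiple of $\Psi_\pm^{\bar e}(\theta)$. So (a) holds with an additional factor $k_e\ne0$ on the right-hand side. At $\theta_1-\theta_2=i\pi$, \eqref{connection} shows that $s^*F$, with the $s$ of Case A, is at each height a multiple of the $s^*$ of Case B. So (c) holds with a constant $k_a\ne0$ on $\cV_a$ in place of $1$. As in Lemma \ref{formal} we get $\Phi(\theta)\Phi(\theta+i\pi)=k_as$, so that the $\Phi_e$ are bounded. Multiplying (c) by $\Phi_e(\theta)$ from the left we then find $k_a=k_b$. We rescale all $\Phi_e$ by one constant to achieve $k_a=1$. Now $\Phi_e\Phi_e^*=k_e$, so $k_e>0$, and $k_ek_{\bar e}=1$. Since the graph is a tree, a rescaling of the inner products on the spaces $\cV_a$ makes all $k_e$ equal to $1$. Lemma \ref{formal} finishes Case B.

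\subsection{Case A}

Here we keep the graded space $\cV^0$, so that \eqref{Cardy} follows from \eqref{character}. We change the operators and the inner product.

\emph{The twist.} We fix a branch of $\ln q$. We consider modules which have a level $k$ and an action of $\tau$, namely $V$, $\cV^0$, the graded dual $\cV^{0*}$ and their tensor products. We write $t_1=q^{\hh+k/2}$, so that $\tau$ reverses $\hh$. On a product of two such modules the universal $R$-matrix \cite{FR,KT} acts as
\[
\cR_{12}=Z_{12}\,q^{\hh_1\hh_2/2}\,\Theta_{12},\qquad Z_{12}\coloneqq q^{-(k_1D_2+k_2D_1)/2}.
\]
Here $\Theta=1+\dots$ is a series whose $n$th term lies in $U\otimes U$, raises $D_1$ by $n$ and lowers $D_2$ by $n$. It commutes with $\tau\otimes\tau$, and $\cR$ satisfies $\cR_{12,3}=\cR_{13}\cR_{23}$, $\cR_{1,23}=\cR_{13}\cR_{12}$ and the Yang--Baxter equation. On $V\otimes V$ we have \cite{FR,JKOS}
\begin{equation}\label{RVV}
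\Theta^{-1}=\frac{(x^2z^2;x^4)^2}{(z^2;x^4)(x^4z^2;x^4)}\Big(\frac{1-z/x}{1-xz}P_1+P_2+P_3+\frac{1+z/x}{1+xz}P_4\Big).
\end{equation}

For $|\eta|<1$ let $\mathsf T_\eta$ conjugate such a series by $1\otimes\tau$ and multiply its $n$th term by $\eta^n$. The equation
\begin{equation}\label{twist}
\cE=\mathsf T_\eta\big(q^{\hh_1\hh_2/2}\,\Theta\,\cE\big),\qquad\cE=q^{-\hh_1\hh_2/4}(1+\dots),
\end{equation}
is solved uniquely by recursion. The terms of its solution $\cE_{12}[\eta]$ are continuous in $\eta$, and all but the first vanish at $\eta=0$. In each factor $\cE$ commutes with those homomorphisms which commute with $\tau$.

\begin{lemma}\label{cocycle}
Let $\eta'=\eta q^{-k_2}$ and $0<|\eta|,|\eta'|<1$. Then $\cE_{12,3}[\eta]\,\cE_{12}[\eta']=\cE_{1,23}[\eta']\,\cE_{23}[\eta]$.
\end{lemma}

\begin{proof}
Let $\mathsf t\coloneqq\tau\,(\eta q^{(k_3-k_1-k_2)/2})^{-D}$. By the Yang--Baxter equation, $\mathsf A\coloneqq\mathsf t_3\cR_{13}\cR_{23}$ and $\mathsf B\coloneqq\mathsf t_2\mathsf t_3\cR_{13}\cR_{12}$ commute. Let $\mathsf A_0\coloneqq\mathsf t_3Z_{13}Z_{23}$ and $\mathsf B_0\coloneqq\mathsf t_2\mathsf t_3Z_{13}Z_{12}$. Equation \eqref{twist} says that $\cE_{12,3}^{-1}\mathsf A\,\cE_{12,3}=\mathsf A_0$. Conjugation by $\mathsf A_0^2$ multiplies a term which lowers $D_3$ by $n$ by the factor $\eta^{2n}$. As $\cE_{12,3}^{-1}\mathsf B\,\cE_{12,3}$ commutes with $\mathsf A_0$, it equals its part with $n=0$, that is,
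\[
q^{(\hh_1+\hh_2)\hh_3/4}\;\mathsf t_2\mathsf t_3Z_{13}\,q^{\hh_1\hh_3/2}\,\cR_{12}\;q^{-(\hh_1+\hh_2)\hh_3/4}=\mathsf t_2\mathsf t_3Z_{13}\cR_{12}.
\]
By \eqref{twist}, $\cE_{12}[\eta']$ conjugates this to $\mathsf B_0$, and it commutes with $\mathsf A_0$. So the left-hand side of the claim conjugates $(\mathsf A,\mathsf B)$ to $(\mathsf A_0,\mathsf B_0)$. In the same way $\cE_{1,23}[\eta']$ conjugates $(\mathsf A,\mathsf B)$ to $(\mathsf t_3Z_{13}\cR_{23},\mathsf B_0)$, and $\cE_{23}[\eta]$ takes this pair to $(\mathsf A_0,\mathsf B_0)$. The quotient of the two sides thus commutes with $\mathsf A_0^2$ and $\mathsf B_0^2$. So it equals its leading term, which is $1$.
\end{proof}

\emph{The operators.} For $0\le y<x$ we define $\Phi\coloneqq k\,\cE_{\cV^0,V}[y]^{-1}\Phi^0$ with a constant $k\ne0$. By Lemma \ref{cocycle} and induction,
\begin{equation}\label{products}
\Phi(\theta_1)\cdots\Phi(\theta_n)=k^nF_n^{-1}\,\cE_{\cV^0,V^{\otimes n}}[y]^{-1}\,\Phi^0(\theta_1)\cdots\Phi^0(\theta_n).
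\end{equation}
Here $F_n$ is an invertible power series in the ratios $\zeta_{j+1}/\zeta_j$ which acts on the spins only, and $F_2=\cE_{V,V}[y]$. Solving \eqref{twist} with \eqref{RVV} we find $F_2^{-1}=q^{\sigma^z\otimes\sigma^z/4}\phi(z)\phi^0(z)^{-1}$, where $\phi^0$ is $\phi$ at $y=0$. The factor $\cE_{\cV^0,V\otimes V}^{-1}$ preserves the exchange relation with $R^0$. So \eqref{factorisation} gives (b). At $z=x$ the map $s^*$ is a homomorphism onto the trivial module and commutes with $\tau$. So it removes this factor, and (c) holds if $k^2=q^{1/4}\phi_1^0(x)/\phi_1(x)$. Since $\cE_{\cV^0,V}$ is an invertible power series in $\zeta$, the singular vectors of $\Phi$ are those of $\Phi^0$, and (d) holds. Replacing $\zeta$ by $-\zeta$ conjugates $\cE_{\cV^0,V}$ by $\sigma^z$, which gives (V5).

\emph{The modes generate $\cV^0$ from $u_0$.} Let $\iota$ be the canonical invariant in the completion of $\cV^0\otimes\cV^{0*}$, and let $\mathrm{ev}\colon\cV^{0*}\otimes\cV^0\to\C$ be the evaluation. We apply Lemma \ref{cocycle} to $\cV^0\otimes\cV^{0*}\otimes\cV^0$ with $\eta'=y$ and $\eta=y/q$. This is allowed because $y<x$. We obtain
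\[
(1\otimes\mathrm{ev})\,\cE_{23}\cE_{12}^{-1}\,(\iota\otimes1)=(1\otimes\mathrm{ev})\,\cE_{1,23}^{-1}\cE_{12,3}\,(\iota\otimes1)=1 .
\]
So the tensor $\cE_{12}^{-1}\iota$ is non-degenerate in every degree. Only the leading term of $\cE_{23}$ acts on $u_0$, and hence
\[
\cE_{1,23}^{-1}(\iota\otimes u_0)=\cE_{23}\cE_{12}^{-1}(\iota\otimes u_0)=(\Gamma\otimes1)\iota\otimes u_0
\]
with an invertible, degree-preserving operator $\Gamma$. We apply to the last two factors the homomorphism $(\mathrm{ev}\otimes1)(1\otimes\Phi^0\cdots\Phi^0)$. This shows that, on the vector $u_0$, the factor $\cE^{-1}$ in \eqref{products} may be replaced by $\Gamma$. As the modes of $\Phi^0$ generate $\cV^0$ from $u_0$, so do those of $\Phi$.

\emph{The inner product.} On the free algebra in the modes we define an anti-linear anti-involution by $\Phi_{\pm,n}^\dagger\coloneqq x^n\Phi_{\mp,-n}$. Let $\varpi(A)$ be the coefficient of $u_0$ in $Au_0$. We claim that $\overline{\varpi(A^\dagger)}=\varpi(A)$.

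Either functional, applied to $\Phi(\theta_1)\cdots\Phi(\theta_n)$, gives a series $f=\sum_{\mathbf j\in\Z^n}f_{\mathbf j}\zeta^{\mathbf j}$. In it only those $\mathbf j$ occur whose partial sums are non-positive and whose total sum is zero. By \eqref{factorisation}, $\zeta_{i+1}^{P_2+P_3}\phi(\zeta_{i+1}/\zeta_i)^{-1}f$ is symmetric in $\zeta_i$ and $\zeta_{i+1}$, where the matrices act on the spins $i$ and $i+1$. For the second functional we use here that $\phi$ is real and invariant under path reversal. If $\mathbf j\ne0$, then $j_i<j_{i+1}$ for some $i$. The symmetry then expresses $f_{\mathbf j}$ through coefficients whose $i$th partial sum is larger and whose other partial sums are the same. So $f$ is determined by $f_0$. The two functionals have the same $f_0$, because $\Phi_{+,0}\Phi_{-,0}u_0$ is a positive multiple of $u_0$. This proves the claim.

Consequently $\langle Au_0,A'u_0\rangle\coloneqq\varpi(A^\dagger A')$ is a well-defined Hermitian form on $\cV^0$ which satisfies (a). Its kernel is graded and invariant under the modes, so it is zero by (d). In each degree the form depends continuously on $y\in[0,x)$. At $y=0$ we have $\Phi=\pm q^{-\hh^2/8}\Phi^0q^{\hh^2/8}$, and the form is positive definite by Lemma \ref{trig}. Being non-degenerate, it is positive definite for all $y<x$. Lemma \ref{formal} finishes Case A. \qed

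\smallskip
We finally note that $\tau\Phi_\pm\tau=\Phi_\mp$. Hence $\tau$ is unitary, and $\omega^\Lambda$ is invariant under conjugation of all spins by $\sigma^x$. Invariance under $\sigma^z$ follows from (V5) by shifting all rapidities by $\Lambda$.

\section{Proof of Theorem \ref{thm Potts}}\label{app Potts}

A translation-invariant state is a ground state if and only if it minimises the energy per site \cite[Theorem 6.2.58]{BR}. The implication from left to right is proved by replacing the state on a long interval. It holds for the anyon chain too, because any two heights are joined by a path of bounded length. We set
\[
E_{2j-1}\coloneqq3^{-1/2}(1+\mathsf X_j+\mathsf X_j^*),\qquad E_{2j}\coloneqq3^{-1/2}(1+\mathsf Z_j\mathsf Z_{j+1}^*+\mathsf Z_j^*\mathsf Z_{j+1}).
\]
Up to constants, the Potts Hamiltonian is $-\sum_jE_j$.

\emph{A ground state with the claimed entropy.} The operators $E_1,\dots,E_{2\ell-1}$ generate the algebra of all operators on $(\C^3)^{\otimes\ell}$ which commute with the permutations of the three colours. This algebra is isomorphic, generator by generator, to the one generated by the operators in \eqref{anyons} on $\cH_{2\ell}$ for $m=6$. Both are the Jones algebra of index three \cite{GHJ}. We restrict a state from Theorem \ref{thm anyons} to these algebras and extend it to the Potts chain by averaging over the colours. The extension is translation invariant and minimises the energy per site. In both representations the commutant has bounded dimension. So both entropies differ by $\mathcal O(1)$ from the entropy on the Jones algebra, and the formula follows with $\cc=4/5$.

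\emph{Uniqueness on diagonal observables.} Let $H_N$ be the Hamiltonian on $N$ sites. If $\mathsf V$ is diagonal in the colour basis, then
\[
\tr\e^{-b(H_N-\eta\mathsf V)}=\tr\e^{-bH_N}\cdot\E\exp\Big(\eta\int_0^b\mathsf V(a(t))\dd t\Big).
\]
Here $a$ is the Markov field obtained by colouring independently the clusters of the self-dual space-time random-cluster model with cluster weight $3$. By \cite[Theorem 1.5]{DLM}, the free and wired infinite-volume measures of this model coincide and have no infinite cluster. Let $\mu$ be the resulting law of the colours at time zero.

Given the colours outside a box, the clusters inside are stochastically dominated by the wired measure, and off the boundary clusters they have the free law. So the law of the colours deep inside a large box is close to its infinite-volume limit, uniformly in the colours outside. Let $O$ be real, local and diagonal, and let $\epsilon>0$. We divide space-time into $M\times M$ boxes and let $\mathsf V$ be the sum of those translates of $O$ which fit into a box. For large $M$ and $0<\eta<1$, the conditional expectation of the factor belonging to one box is at most $\exp(M^2[\eta(\mu(O)+\epsilon)+C_M\eta^2])$. We multiply these bounds.

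If $\omega$ is a ground state, then $\ln\tr\e^{-b(H_N-\eta\mathsf V)}\ge-b\,\omega(H_N-\eta\mathsf V)$ and $\ln\tr\e^{-bH_N}\le-b\,\omega(H_N)+Cb+N\ln3$. We divide by $bN\eta$ and let first $b,N\to\infty$, then $\eta\to0$ and then $M\to\infty$. This gives $\omega(O)\le\mu(O)+\epsilon$. Replacing $O$ by $-O$ we conclude that $\omega=\mu$ on diagonal observables.

\emph{Uniqueness.} Let $\mu_j$ be the image of $\mu$ under the cyclic shift of the colour at the site $j$. It is equivalent to $\mu$, because a cluster can be cut just before and just after time zero. Let $\Xi$ be the cyclic vector of $\omega$. The diagonal observables generate from $\Xi$ a copy of $\mathrm L^2(\mu)$. By the Cauchy--Schwarz inequality, the projection $f$ of $\mathsf X_j\Xi$ onto it satisfies $|f|\le f_j\coloneqq(\mathrm d\mu_j/\mathrm d\mu)^{1/2}$. On the other hand, consider the vector on $N$ sites whose components are the square roots of the $\mu$-probabilities. It has the same diagonal energy as $\omega$, and gives each $\mathsf X_j$ an expectation of at least $\int f_j\dd\mu$. As $\omega$ minimises the energy, we get $f=f_j$. Since $f_j$ has norm one, $\mathsf X_j\Xi=f_j$. So the whole representation is determined by $\mu$, and so is $\omega$. \qed

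\section{Concluding remarks}\label{concluding}

\begin{enumerate}
\item Except for the Potts chain we have not proved that the translation-invariant ground state is unique. For the critical XXZ chain uniqueness is expected. It is known at $\Delta=0$ \cite{AM}, and we refer to \cite{Ryan} for recent progress. Theorems \ref{thm fermions} and \ref{thm anyons} concern the states $\omega^\Lambda$ and all their limit points.

\item In Case B we do not obtain the whole crossover. The lower bound in Theorem \ref{thm main} does not involve $\varepsilon$. The matching upper bound follows for $\ln\ell\le c\Lambda$ and, by \eqref{SSA}, for $\ln\ell\ge\Lambda/2$. In between one would need an exact substitute for (R3).

\item At criticality the error term should be $\mathcal O(1)$ rather than $\mathcal O(\ln\ln\ell)$. Since we rely on strong subadditivity, our proof does not cover R\'enyi entropies.

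\item Sections \ref{sec prelim} to \ref{sec upper} use the model only through Proposition \ref{prop R} and Theorem \ref{thm V}, but integrability is essential for these. Non-integrable chains, and interacting fermions in higher dimensions, remain open.
\end{enumerate}

\begin{thebibliography}{99}\small
\bibitem{ABF} G.~E.~Andrews, R.~J.~Baxter, P.~J.~Forrester, Eight-vertex SOS model and generalized Rogers--Ramanujan-type identities, J. Stat. Phys. 35 (1984).
\bibitem{AM} H.~Araki, T.~Matsui, Ground states of the XY-model, Commun. Math. Phys. 101 (1985).
\bibitem{ABRR} D.~Arnaudon, E.~Buffenoir, E.~Ragoucy, Ph.~Roche, Universal solutions of quantum dynamical Yang--Baxter equations, Lett. Math. Phys. 44 (1998).
\bibitem{Bax} R.~J.~Baxter, \emph{Exactly Solved Models in Statistical Mechanics}, Academic Press, 1982.
\bibitem{BR} O.~Bratteli, D.~W.~Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, Springer, 1997.
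\bibitem{CC} P.~Calabrese, J.~Cardy, Entanglement entropy and quantum field theory, J. Stat. Mech. (2004) P06002.
\bibitem{CH} H.~Casini, M.~Huerta, A finite entanglement entropy and the c-theorem, Phys. Lett. B 600 (2004).
\bibitem{DJO} E.~Date, M.~Jimbo, M.~Okado, Crystal base and $q$-vertex operators, Commun. Math. Phys. 155 (1993).
\bibitem{DFJMN} B.~Davies, O.~Foda, M.~Jimbo, T.~Miwa, A.~Nakayashiki, Diagonalization of the XXZ Hamiltonian by vertex operators, Commun. Math. Phys. 151 (1993).
\bibitem{DL} A.~Deleporte, G.~Lambert, Widom's conjecture: variance asymptotics and entropy bounds for counting statistics of free fermions, arXiv:2405.07796.
\bibitem{DF} A.~De Luca, F.~Franchini, Approaching the restricted solid-on-solid critical points through entanglement: one model for many universalities, Phys. Rev. B 87 (2013).
\bibitem{DLM} H.~Duminil-Copin, J.-H.~Li, I.~Manolescu, Universality for the random-cluster model on isoradial graphs, Electron. J. Probab. 23 (2018).
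\bibitem{EER} E.~Ercolessi, S.~Evangelisti, F.~Ravanini, Exact entanglement entropy of the XYZ model and its sine-Gordon limit, Phys. Lett. A 374 (2010).
\bibitem{Fei} A.~Feiguin et al., Interacting anyons in topological quantum liquids: the golden chain, Phys. Rev. Lett. 98 (2007).
\bibitem{FJMMN} O.~Foda, M.~Jimbo, T.~Miwa, K.~Miki, A.~Nakayashiki, Vertex operators in solvable lattice models, J. Math. Phys. 35 (1994).
\bibitem{Fre} K.~Fredenhagen, A remark on the cluster theorem, Commun. Math. Phys. 97 (1985).
\bibitem{FR} I.~B.~Frenkel, N.~Yu.~Reshetikhin, Quantum affine algebras and holonomic difference equations, Commun. Math. Phys. 146 (1992).
\bibitem{Fro} C.~Fr{\o}nsdal, Quasi-Hopf deformations of quantum groups, Lett. Math. Phys. 40 (1997).
\bibitem{GHJ} F.~M.~Goodman, P.~de la Harpe, V.~F.~R.~Jones, \emph{Coxeter Graphs and Towers of Algebras}, Springer, 1989.
\bibitem{Has} M.~B.~Hastings, An area law for one-dimensional quantum systems, J. Stat. Mech. (2007) P08024.
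\bibitem{JKOS} M.~Jimbo, H.~Konno, S.~Odake, J.~Shiraishi, Quasi-Hopf twistors for elliptic quantum groups, Transform. Groups 4 (1999).
\bibitem{JM} M.~Jimbo, T.~Miwa, \emph{Algebraic Analysis of Solvable Lattice Models}, CBMS 85, Amer. Math. Soc., 1995.
\bibitem{JMO} M.~Jimbo, T.~Miwa, Y.~Ohta, Structure of the space of states in RSOS models, Int. J. Mod. Phys. A 8 (1993).
\bibitem{JK} B.-Q.~Jin, V.~E.~Korepin, Quantum spin chain, Toeplitz determinants and the Fisher--Hartwig conjecture, J. Stat. Phys. 116 (2004).
\bibitem{Kac} V.~G.~Kac, \emph{Infinite Dimensional Lie Algebras}, 3rd ed., Cambridge Univ. Press, 1990.
\bibitem{Kor} V.~E.~Korepin, Universality of entropy scaling in one dimensional gapless models, Phys. Rev. Lett. 92 (2004).
\bibitem{LW} H.~J.~Landau, H.~Widom, Eigenvalue distribution of time and frequency limiting, J. Math. Anal. Appl. 77 (1980).
\bibitem{LSS} H.~Leschke, A.~V.~Sobolev, W.~Spitzer, Scaling of R\'enyi entanglement entropies of the free Fermi-gas ground state: a rigorous proof, Phys. Rev. Lett. 112 (2014).
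\bibitem{MZ} P.~Ma, D.~Zheng, Widom asymptotics for spatial compressions of Schr\"odinger spectral projections, arXiv:2610.29076.
\bibitem{OAI} OpenAI, A two-dimensional area law from a global spectral gap, preprint (2026), github.com/openai/math.
\bibitem{PKL} I.~Peschel, M.~Kaulke, \"O.~Legeza, Density-matrix spectra for integrable models, Ann. Phys. (Leipzig) 8 (1999).
\bibitem{PS} P.~Pfeiffer, W.~Spitzer, Logarithmically enhanced area-laws for fermions in vanishing magnetic fields in dimension two, arXiv:2307.01699.
\bibitem{Ryan} K.~Ryan, The spin-1/2 Heisenberg XXZ chain and the Lorentz mirror model with loop weight 2, arXiv:2608.21306.
\bibitem{Sob} A.~V.~Sobolev, Pseudo-differential operators with discontinuous symbols: Widom's conjecture, Mem. Amer. Math. Soc. 222 (2013).
\bibitem{KT} V.~N.~Tolstoy, S.~M.~Khoroshkin, The universal $R$-matrix for quantum untwisted affine Lie algebras, Funct. Anal. Appl. 26 (1992).
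\bibitem{VLRK} G.~Vidal, J.~I.~Latorre, E.~Rico, A.~Kitaev, Entanglement in quantum critical phenomena, Phys. Rev. Lett. 90 (2003).
\bibitem{Wes} R.~Weston, The entanglement entropy of solvable lattice models, J. Stat. Mech. (2006) L03002.
\bibitem{Win} A.~Winter, Tight uniform continuity bounds for quantum entropies, Commun. Math. Phys. 347 (2016).
\end{thebibliography}

\end{document}
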